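\documentclass[a4paper, 12pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\newcommand{\ee}{\varepsilon}
\newcommand{\inp}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\twoone}{II$_1$ }
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
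\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\keys}[1]{{\small \textbf{\textit{Keywords---}} #1}}

\begin{document}

\title{Classification of Higman--Thompson \twoone Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the von Neumann algebras of two Higman--Thompson groups $V_{n,r}$ are stably isomorphic only when the groups are isomorphic, and that these factors have trivial fundamental group. More generally, the factor of the topological full group of an irreducible one-sided shift of finite type remembers the $K$-theory of the associated Cuntz--Krieger algebra. The proof locates commuting pairs of subfactors by deforming the group factor inside a generalized wreath product.
\end{abstract}

\maketitle

\keys{II$_1$ Factors, Higman--Thompson Groups, Topological Full Groups, Primeness, Generalized Wreath Products, Deformation/Rigidity}

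\section{Introduction}
\label{sect-intro}

To show that a \twoone factor is prime, one has to control its commuting subalgebras. When the control is precise enough to list these subalgebras, it also produces isomorphism invariants, as in the unique prime factorization theorem of Ozawa and Popa \cite{OP04}. Popa's spectral gap argument \cite{Po08} gives such control when the factor has a deformation built from a group action with amenable stabilizers. Large stabilizers are harder to handle. For generalized wreath products, Patchell \cite{Pa23} obtained primeness in their presence by using the fact that the relevant subalgebras are relative commutants. His argument builds on the weak bicentralization technique of Bannon, Marrakchi and Ozawa \cite{BMO20} and of Isono and Marrakchi \cite{IM22}.

The Higman--Thompson groups $V_{n,r}$ \cite{Hi74} are an extreme case. They act on a Cantor set by prefix replacements, and $V_{2,1}$ is Thompson's group $V$. In the action which defines their natural deformation, the stabilizers are again Higman--Thompson groups. The factors $L(V_{n,r})$ are full, by work of Haagerup and Olesen \cite{HO17} and of Bashwinger and Zaremsky \cite{BZ22}. De Santiago, DeBonis and Khan \cite{dSDK23} proved that $L(V_{n,1})$ is prime, as is the factor of its circular subgroup $T_{n,1}$. As far as we are aware, however, no two of the factors $L(V_{n,r})$ have been distinguished, and their fundamental groups have not been computed. In this paper we classify them, together with all of their amplifications.

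\begin{thm}
\label{thm-HT}
Let $n,n'\geq 2$, $r,r'\geq 1$ and $t>0$. The following are equivalent:
\begin{enumerate}
\item[(a)] $L(V_{n,r})\cong L(V_{n',r'})^t$.
\item[(b)] $t=1$, $n=n'$ and $\gcd(n-1,r)=\gcd(n-1,r')$.
\item[(c)] $t=1$ and $V_{n,r}\cong V_{n',r'}$.
\end{enumerate}
In particular, $L(V_{n,r})$ has trivial fundamental group.
\end{thm}

The equivalence of (b) and (c) is due to Higman \cite{Hi74} and Pardo \cite{Pa11}. The implication from (a) to (b) is a special case of a result on the topological full groups studied by Matui \cite{Ma15}. Let $E$ be a finite, strongly connected directed graph which is not a cycle, and let $X$ be a nonempty clopen set of infinite paths in $E$. We write $\cV(E,X)$ for the group of prefix replacement homeomorphisms of $X$. The set $X$ has a class $[X]$ in the group $K_E$, which is the $K_0$-group of the Cuntz--Krieger algebra of $E$. The definitions are recalled in Section \ref{subsect-groups}.

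\begin{thm}
\label{thm-SFT}
Suppose that $L(\cV(E,X))\cong L(\cV(E',X'))^t$ for some $t>0$. Then there is an isomorphism $K_E\to K_{E'}$ which sends $[X]$ to $[X']$. If $[X]$ has finite order, then $t=1$.
\end{thm}

Let $A_E$ be the adjacency matrix of $E$. The pair $(K_E,[X])$ and the integer $\det(1-A_E)$ determine $\cV(E,X)$ up to isomorphism (Theorem 6.2 of \cite{Ma15}). This integer is $\pm|K_E|$ if $K_E$ is finite, and $0$ otherwise. Hence a stable isomorphism class of factors arises from at most two of these groups, and from only one when $K_E$ is infinite. We do not know whether the factor detects the sign.

Both theorems follow from a von Neumann algebraic counterpart of Rubin's reconstruction theorem \cite{Ru89}. For a subgroup $\Lambda<\cV(E,X)$ and a clopen set $U\subset X$, let $\Lambda_U$ be the group of elements of $\Lambda$ which fix $U^c=X\setminus U$ pointwise, and let $\Norm(U)=\{g\in\Lambda:gU=U\}$. The group $\Lambda$ is \emph{micro-supported} if $\Lambda_U\neq\{e\}$ whenever $U\neq\emptyset$. A \emph{spectral gap pair} in a \twoone factor is a pair of \twoone subfactors which have spectral gap and are each other's relative commutants (Definition \ref{defn-pair}).

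\begin{thm}
\label{thm-main}
Let $\Lambda<\cV(E,X)$ be micro-supported and let $N=L\Lambda$. Let $q\in N$ be a nonzero projection and let $(P,Q)$ be a spectral gap pair in $qNq$.
\begin{enumerate}
\item[(a)] There are a clopen set $\emptyset\neq U\subsetneq X$ and a partial isometry $v\in N$ such that $vv^*=q$ and $v^*(P\vee Q)v\subset L(\Norm(U))$.
\item[(b)] If $\Lambda=\cV(E,X)$, then $v^*(P\vee Q)v$ is a corner of $L\Lambda_U\ovt L\Lambda_{U^c}$. Up to unitary conjugacy in this corner, $v^*Pv=(L\Lambda_U)^s$ and $v^*Qv=(L\Lambda_{U^c})^{s'}$, where $ss'=\tau(q)$.
\end{enumerate}
\end{thm}

This also gives a complete primeness criterion for full micro-supported examples, and it separates Thompson's group $T$ from $V$.

\begin{cor}
\label{cor-prime}
Let $\Lambda<\cV(E,X)$ be micro-supported and suppose that $L\Lambda$ is full. Then $L\Lambda$ is prime if and only if there is no clopen set $\emptyset\neq U\subsetneq X$ with $\Lambda=\Lambda_U\times\Lambda_{U^c}$.
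\end{cor}

\begin{cor}
\label{cor-T}
The factor $LT$ is not stably isomorphic to $LV$, nor to any other $L(\cV(E,X))$.
\end{cor}

In contrast with many rigidity theorems for group factors, the isomorphisms in Theorem \ref{thm-HT} need not be induced by group isomorphisms. Indeed, Example \ref{eg-circle} gives a circle of automorphisms of $LV$ of which only finitely many are inner.

Our deformation is a Bernoulli version of the Gaussian deformation associated to a cocycle \cite{Si11}. The cocycle comes from the commensurated set used by Farley, Hughes and Matui to prove the Haagerup property \cite{Fa03,Hu09,Ma15}. As in \cite{Pa23}, weak bicentralization compensates for the large stabilizers. The additional step is to determine exactly where $P$ and $Q$ are supported. We attach to the pair a commuting family of projections, which can be thought of as two disjoint random open subsets of $X$ on which $P$ and $Q$ respectively act trivially. We then use the independence of the Bernoulli coordinates to show that these two sets cover $X$, and so are clopen.

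Section \ref{sect-prelim} collects definitions and general lemmas. Section \ref{sect-examples} gives examples of spectral gap pairs and of automorphisms. Section \ref{sect-support} constructs the projections just described, and Section \ref{sect-deform} proves Theorem \ref{thm-main}. The remaining results are deduced in Section \ref{sect-applications}.

\section{Preliminaries}
\label{sect-prelim}

\subsection{Groups of prefix replacements}
\label{subsect-groups}

Throughout, $E$ is a finite, strongly connected directed graph which has at least one edge and is not a cycle. Its space $E^\infty$ of one-sided infinite paths is a Cantor set. For a finite path $\mu$ we denote by $|\mu|$ its length, by $\partial\mu$ its terminal vertex, and by $C_\mu\subset E^\infty$ the cylinder of paths which begin with $\mu$. Vertices are paths of length $0$. Define
$$\iota_\mu:C_{\partial\mu}\to C_\mu,\qquad \iota_\mu(x)=\mu x.$$
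If $\mu\neq\nu$, then the equation $\mu x=\nu x$ has at most one solution. So $\iota_\mu$ and $\iota_\nu$ agree on a nonempty open set only when $\mu=\nu$.

A \emph{prefix replacement} is a homeomorphism between clopen subsets of $E^\infty$ which is locally of the form $\mu x\mapsto\nu x$, with $\partial\mu=\partial\nu$. For a nonempty clopen set $X$, the prefix replacements $X\to X$ form the countable group $\cV(E,X)$. Note that $\cV(E,X)_U=\cV(E,U)$ for $\emptyset\neq U\subset X$.

Let $K_E$ be the abelian group generated by the vertices $v$ of $E$, subject to the relations $v=\sum_a\partial a$, where $a$ runs over the edges leaving $v$. A clopen set $U=\bigsqcup_j C_{\mu_j}$ has the class $[U]=\sum_j\partial\mu_j\in K_E$. We use two standard facts (see Section 6 of \cite{Ma15}):
\begin{itemize}
\item Every nonempty clopen set has a nonempty proper clopen subset of any prescribed class.
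\item Two nonempty clopen sets are related by a prefix replacement if and only if they have the same class.
\end{itemize}
In particular, two nonempty proper clopen subsets of $X$ lie in the same $\cV(E,X)$-orbit exactly when their classes agree. If $E$ has one vertex and $n$ loops and $X$ is a union of $r$ disjoint cylinders, then $\cV(E,X)=V_{n,r}$, $K_E=\bZ/(n-1)\bZ$ and $[X]=r$.

\begin{notation}
\label{not-I}
Let $I$ be the countable set of prefix replacements $f:C_v\to U_f$, where $v$ is a vertex and $U_f\subset X$. Let $I_0=\{\iota_\mu:C_\mu\subset X\}$. A subgroup $\Lambda<\cV(E,X)$ acts on $I$ by composition, and the stabilizer of $f$ is $\Lambda_{U_f^c}$. For every $g\in\Lambda$ we have $g^{\pm1}\iota_\mu\in I_0$ once $|\mu|$ is large enough. Hence $gI_0\triangle I_0$ is finite.

We write $f\geq f'$ if $f'=f\circ\iota_\nu$ for some finite path $\nu$. This relation is $\Lambda$-invariant and implies $U_f\supset U_{f'}$. If $f\in I_0$ and $f\geq f'$, then $f'\in I_0$. Fix $k_0$ such that $X$ is a union of cylinders of length $k_0$. Counting prefixes gives, for $\iota_\mu\in I_0$,
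\begin{equation}
\label{eq-ancestors}
|\mu|-k_0+1\ \leq\ |\{f\in I_0:f\geq\iota_\mu\}|\ \leq\ |\mu|+1.
\end{equation}
When $N=L\Lambda$ we abbreviate $N_U=L\Lambda_U$.
\end{notation}

\begin{lem}
\label{lem-commutant}
Let $\Lambda<\cV(E,X)$ be micro-supported and $N=L\Lambda$. Then $N_U'\cap N=N_{U^c}$ for every clopen set $U\subset X$. In particular, $N_U$ is a \twoone factor if $U\neq\emptyset$, and $(N_U\vee N_{U^c})'\cap N=\bC1$.
\end{lem}

\begin{proof}
If $W\neq\emptyset$ then $\Lambda_W$ is infinite, because $W$ contains infinitely many disjoint nonempty clopen sets. Given $g\notin\Lambda_{U^c}$, pick a nonempty clopen $W\subset U$ with $gW\cap W=\emptyset$. No nontrivial element of $\Lambda_W$ commutes with $g$, so $g$ has infinitely many conjugates under $\Lambda_U$. The claims follow.
\end{proof}

\subsection{Intertwining by bimodules}
\label{subsect-intertwine}

Let $(N,\tau)$ be a tracial von Neumann algebra, let $q,r\in N$ be projections, and let $A\subset qNq$ and $B\subset rNr$ be von Neumann subalgebras. We denote by $\cI(A,B)$ the closed span of the $A$-$B$-subbimodules of $qL^2(N)r$ which have finite right dimension. We denote by $\cJ(A,B)$ the closed span of those which have finite left dimension. In Popa's notation \cite{Po06}, $A\prec_NB$ means $\cI(A,B)\neq0$, and $B\prec_NA$ means $\cJ(A,B)\neq0$.

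Both spaces are invariant under $A$, under $B$, and under every bounded $A$-$B$-bimodular operator. Therefore the projections onto them are central in the von Neumann algebra generated by the left action of $A$ and the right action of $B$.

An \emph{intertwining row} is an element $v\in M_{1,d}(qNr)$ such that $xv=v\phi(x)$ for all $x\in A$, where $\phi:A\to M_d(B)$ is a normal, possibly non-unital, $*$-homomorphism. The space $\cI(A,B)$ is the closed right $B$-module generated by the entries of all intertwining rows. Indeed, a bimodule of finite right dimension is a direct sum of finitely generated ones. A basis of such a summand is a row $\xi$ of $L^2$-vectors with $x\xi=\xi\phi(x)$, and we can cut $\xi$ by spectral projections of $\xi\xi^*$.

We need Popa's criterion for individual vectors. If $N=L\Lambda$ and $D\subset\Lambda$, we write $e_D$ for the projection onto $\ell^2(D)$.

\begin{lem}
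\label{lem-tight}
Let $\cG\subset\cU(A)$ be a group which generates $A$, and let $\xi\in qL^2(N)r$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\xi\in\cI(A,B)$.
\item[(b)] For every $\ee>0$ there are $\eta_1,\ldots,\eta_k\in qL^2(N)r$ such that each $u\xi$, $u\in\cG$, lies within $\ee$ of $\sum_j\eta_j(B)_1$.
\end{enumerate}
If $N=L\Lambda$ and $B=L\Sigma$ for a subgroup $\Sigma$, they are also equivalent to:
\begin{enumerate}
\item[(c)] For every $\ee>0$ there is a finite set $F\subset\Lambda$ such that $\|(1-e_{F\Sigma})u\xi\|_2\leq\ee$ for all $u\in\cG$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors satisfying (b) form a closed right $B$-module which contains the entries of every intertwining row. So (a) implies (b). Approximating the $\eta_j$ by finitely supported vectors shows that (b) implies (c).

Assume (b) or (c), and let $\ee>0$. There is a projection $e$ onto a right $B$-submodule of $L^2(N)r$ of finite dimension such that $\|(1-e)u\xi\|_2\leq\ee$ for all $u\in\cG$. Let $\Tr$ be the canonical trace on the commutant of the right $B$-action. Let $h$ be the element of minimal $\|\cdot\|_{2,\Tr}$-norm in the weakly closed convex hull of $\{u^*eu:u\in\cG\}$. Then $0\leq h\leq q$, $\Tr(h)<\infty$, and $h$ commutes with $A$. So the range of $h$ lies in $\cI(A,B)$. Since $\inp{h\xi}{\xi}\geq\|\xi\|_2^2-\ee^2$, the distance from $\xi$ to $\cI(A,B)$ is at most $\ee$.
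\end{proof}

The next lemma refines Lemma 3.5 of Vaes \cite{Va08}.

\begin{lem}
\label{lem-dual}
Put $A^c=A'\cap qNq$ and $B^c=B'\cap rNr$. Then $\cI(A,B)\subset\cJ(A^c,B^c)$ and $\cJ(A,B)\subset\cI(A^c,B^c)$.
\end{lem}

\begin{proof}
By taking adjoints, it suffices to prove the first inclusion. Put $B^{cc}=(B^c)'\cap rNr\supset B$, and note that $\cJ(A^c,B^c)$ is a right $B^{cc}$-module. Let $v$ be an intertwining row, and embed $B^c$ diagonally in $M_d(rNr)$. Then $vB^cv^*\subset A^c$.

The element $c=E_{M_d(B^{cc})}(v^*v)$ is a $\|\cdot\|_2$-limit of convex combinations $c_0=\sum_jt_jw_j^*v^*vw_j$ with $w_j\in\cU(B^c)$. For every $u\in\cU(B^c)$ we have
$$\Big\|vcu-\sum_jt_j(vuw_j^*v^*)\,vw_j\Big\|_2=\|vu(c-c_0)\|_2\leq\|v\|\,\|c-c_0\|_2.$$
By the mirror image of Lemma \ref{lem-tight}, the entries of $vc$ lie in $\cJ(A^c,B^c)$. So do the entries of $v=\lim_{\ee\to0}vc(c+\ee)^{-1}$.
\end{proof}

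\begin{lem}
\label{lem-OP}
Let $M=M_1\ovt M_2$ be a tensor product of \twoone factors. Let $A,B\subset M$ be \twoone subfactors which are each other's relative commutants. If $A\prec_MM_1$ and $B\prec_MM_2$, then there are a decomposition $M=M_1^s\ovt M_2^{1/s}$ and a unitary $u\in M$ with $uAu^*=M_1^s$ and $uBu^*=M_2^{1/s}$.
\end{lem}

\begin{proof}
Since $A\prec_MM_1$ and $A'\cap M$ is a factor, Proposition 12 of \cite{OP04} lets us assume, after a unitary conjugacy, that $A\subset M_1^s$. Then $B=D\ovt M_2^{1/s}$, where $D=A'\cap M_1^s$ is a factor. As $B\prec_MM_2$, the factor $D$ is not diffuse, so it is a matrix algebra. Finally $A=B'\cap M=D'\cap M_1^s$, and it remains to change $s$.
\end{proof}

If $A$ and $B$ are \twoone factors, an $A$-$B$ \emph{equivalence of dimension} $s\in(0,\infty)$ is an $A$-$B$-bimodule of right dimension $s$ on which $A$ is the commutant of the right action of $B$. Such a bimodule is irreducible, and it exists if and only if $A\cong B^s$.

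\subsection{Spectral gap and weak containment}
\label{subsect-gap}

\begin{defn}
\label{defn-pair}
A von Neumann subalgebra $P\subset(M,\tau)$ has \emph{spectral gap} if there are $a_1,\ldots,a_k\in P$ such that
$$\|\xi-E_{P'\cap M}(\xi)\|_2^2\leq\sum_{i=1}^k\|a_i\xi-\xi a_i\|_2^2\qquad\text{for all }\xi\in L^2(M).$$
A \emph{spectral gap pair} in a \twoone factor $M$ is a pair $(P,Q)$ of \twoone subfactors with spectral gap such that $P'\cap M=Q$ and $Q'\cap M=P$.
\end{defn}

For such a pair we have $(P\vee Q)'\cap M=Z(P)=\bC1$.

\begin{lem}
\label{lem-transfer}
Let $N\subset\tilde N$ be tracial von Neumann algebras such that the $N$-$N$-bimodule $L^2(\tilde N)$ is weakly contained in $L^2(N)$. If $P$ has spectral gap in $qNq$, then it has spectral gap in $q\tilde Nq$.
\end{lem}

\begin{proof}
Let $L_x$ and $R_x$ denote left and right multiplication. The $C^*$-algebra generated by these operators on $L^2(qNq)$ is represented on $L^2(q\tilde Nq)$. It contains $\Delta=\sum_i(L_{a_i}-R_{a_i})^*(L_{a_i}-R_{a_i})$, whose spectrum lies in $\{0\}\cup[1,\infty)$. So it also contains the kernel projection $\pi$ of $\Delta$. The relations $1-\pi\leq\Delta$ and $(L_x-R_x)\pi=0$, for $x\in P$, hold in every representation.
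\end{proof}

\section{Examples of Spectral Gap Pairs and Automorphisms}
\label{sect-examples}

\begin{example}
\label{eg-tensor}
If a full factor is the tensor product of \twoone factors $P$ and $Q$, then $P$ and $Q$ are full. By Theorem 2.1 of \cite{Co76} a full factor has spectral gap in itself. Hence $(P,Q)$ is a spectral gap pair.
\end{example}

\begin{example}
\label{eg-corner}
Let $(P,Q)$ be a spectral gap pair in $M$ and let $p\in P$ be a projection of trace $1/d$. Then $(pPp,Qp)$ is a spectral gap pair in $pMp$. To see this, write $M=M_d(\bC)\otimes pMp$ using matrix units in $P$, and apply the two spectral gap inequalities to vectors $1\otimes\xi$. The matrix entries of the elements $a_i$ then witness the spectral gap in $pMp$.
\end{example}

The examples we are mainly interested in come from clopen sets. For $W=X$ the next statement is the fullness of the factor; compare \cite{HO17,BZ22}.

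\begin{prop}
\label{prop-local}
Let $\Gamma=\cV(E,X)$ and $M=L\Gamma$. For every nonempty clopen set $W\subset X$, the subfactor $M_W$ has spectral gap in $M$. Hence $(M_W,M_{W^c})$ is a spectral gap pair if $W\neq X$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-commutant}, we must show that the conjugation representation of $\Gamma_W$ on $\ell^2(\Gamma\setminus\Gamma_{W^c})$ has no almost invariant vectors. Suppose it does. Then there is a mean $m$ on $\Gamma\setminus\Gamma_{W^c}$ which is invariant under conjugation by $\Gamma_W$. For a clopen set $Y\subset W$ put
$$\ell_Y(g)=|\{f\in I_0\setminus g^{-1}I_0:U_f\subset Y\}|.$$
For $h\in\Gamma_W$ we have $|\ell_{hY}(hgh^{-1})-\ell_Y(g)|\leq2|hI_0\triangle I_0|$. For disjoint $Y,Y'$ the function $\ell_{Y\cup Y'}-\ell_Y-\ell_{Y'}$ is bounded, since only finitely many cylinders meet both sets. Therefore
$$\omega(Y)=\lim_{j\to\infty}\int_{\{\ell_W>j\}}\frac{\ell_Y}{\ell_W}\,dm$$
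is a $\Gamma_W$-invariant, finitely additive measure on the clopen subsets of $W$. Every proper clopen subset of $W$ has arbitrarily many disjoint $\Gamma_W$-translates, so $\omega=0$. Thus
\begin{equation}
\label{eq-mean}
\lim_{j\to\infty}m(\{\ell_W>j\})=0.
\end{equation}

Fix $j$ with $m(\{\ell_W\leq j\})>0$. If $g\iota_\mu\notin I_0$, then the same holds for every prefix of $\mu$ whose cylinder lies in $W$. So there is $l$ with the following property: if $\ell_W(g)\leq j$, $|\mu|=l$ and $C_\mu\subset W$, then $g\iota_\mu\in I_0$. If moreover $g\notin\Gamma_{W^c}$, then $g\iota_\mu=\iota_\nu$ with $\nu\neq\mu$ for one such $\mu$.

Choose $l'$ so that at least two paths of length $l'$ leave each vertex. There is at most one path $\rho$ of length $l'$ for which $C_{\mu\rho}$ meets $C_{\nu\rho}$. Indeed, in that case one of $\mu,\nu$ is the other followed by a loop $\sigma$, and $\rho$ is a prefix of $\sigma\sigma\sigma\cdots$. It follows that $\{\ell_W\leq j\}\setminus\Gamma_{W^c}$ is covered by finitely many of the sets
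$$D_\mu=\{g\in\Gamma:g\iota_\mu\in I_0,\ gC_\mu\cap C_\mu=\emptyset\},\qquad C_\mu\subset W.$$
Fix $\mu$ with $m(D_\mu)>0$.

Let $\mu'$ extend $\mu$ and let $e\neq h\in\Gamma_{C_{\mu'}}$. For $g\in D_\mu$, the element $hgh^{-1}$ equals $gh^{-1}$ on $C_\mu$. So it agrees with $g$ on $C_\mu\setminus C_{\mu'}$ but not on $C_{\mu'}$. Let $\mu''$ be a path between $\mu$ and $\mu'$ with $C_{\mu''}\neq C_{\mu'}$. Then $hgh^{-1}\iota_{\mu''}$ differs from $g\iota_{\mu''}\in I_0$ and agrees with it on a nonempty open set. Hence it does not belong to $I_0$. By taking $\mu'$ long we make $\ell_W$ uniformly as large as we like on $hD_\mu h^{-1}$. This set has measure $m(D_\mu)$, which contradicts \eqref{eq-mean}.
\end{proof}

The last example is not needed later, but it shows that Theorem \ref{thm-HT} cannot be proved by realizing isomorphisms at the level of the groups. It imitates Cuntz's construction of endomorphisms of $\mathcal O_n$ from unitaries \cite{Cu80}.

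\begin{example}
\label{eg-circle}
Let $V$ act on $\{0,1\}^\bN$. For a word $\mu$, let $\sigma_\mu\in V$ be the involution which exchanges $\mu0x$ and $\mu1x$. Put $w_\mu^\theta=\exp(i\theta u_{\sigma_\mu})$ for $\theta\in\bR$. To each partition $\pi$ of $\{0,1\}^\bN$ into cylinders we attach a unitary $w_\pi^\theta$. For the trivial partition it is $1$, and splitting a piece $C_\mu$ in two multiplies it on the right by $w_\mu^\theta$. This is consistent, because the unitaries of disjoint cylinders commute.

Suppose $g\in V$ carries each piece $C_\mu$ of $\pi$ to a piece $C_\nu$ of $\pi'$ by $\mu x\mapsto\nu x$. Set
$$\rho_\theta(u_g)=w_{\pi'}^\theta\,u_g\,(w_\pi^\theta)^*.$$
Since $u_gw_\mu^\theta=w_\nu^\theta u_g$, this is unchanged by refining $\pi$. So it is well defined and multiplicative in $g$. Its trace vanishes unless $g$ lies in the group generated by the $\sigma_\mu$, and in that case we may take $\pi=\pi'$. Thus $\rho_\theta$ preserves the trace and extends to $LV$. If $C_\mu$ is a piece of $\pi$, then $\rho_\theta(u_{\sigma_\mu})=w_\pi^\theta u_{\sigma_\mu}(w_\pi^\theta)^*$. By induction $\rho_\theta(w_\pi^{\theta'})w_\pi^\theta=w_\pi^{\theta+\theta'}$, and so $\rho_\theta\rho_{\theta'}=\rho_{\theta+\theta'}$.

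We obtain a continuous periodic flow on $LV$. At the time for which $w_\mu^\theta=iu_{\sigma_\mu}$, the automorphism $\rho_\theta$ is induced by the homeomorphism which flips every digit. This is an outer automorphism of the infinite simple group $V$, so $\rho_\theta$ is outer. As $LV$ is full, the times at which the flow is inner form a closed, hence discrete, subgroup of $\bR$. In particular $\mathrm{Out}(LV)$ is uncountable, although $\mathrm{Aut}(V)$ is countable and $V$ is perfect.
\end{example}

\section{The Support of a Commuting Pair}
\label{sect-support}

In this section and the next we keep the hypotheses of Theorem \ref{thm-main}. We put $\cH=qL^2(N)$ and write $R_g$ for right multiplication by $u_g$. The group $\cG=\{xy:x\in\cU(P),\ y\in\cU(Q)\}$ generates $P\vee Q$.

\begin{notation}
For a clopen set $U\subset X$, let $p^P_U$ and $p^Q_U$ be the projections of $\cH$ onto $\cI(P,N_{U^c})$ and $\cI(Q,N_{U^c})$ respectively.
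\end{notation}

For example, if $P=N_W$ and $\Lambda=\cV(E,X)$, then $p_U^P$ projects onto the span of the $u_g$ with $gU\cap W=\emptyset$. So $p^P_U$ should be read as the event that $P$ acts trivially on $U$. By Lemmas \ref{lem-commutant} and \ref{lem-dual} we have
\begin{equation}
\label{eq-dual}
p^P_U\cH=\cJ(Q,N_U),\qquad p^Q_U\cH=\cJ(P,N_U).
\end{equation}

\begin{lem}
\label{lem-support}
Let $U,U'\subset X$ be clopen. The following statements hold, also with the roles of $P$ and $Q$ exchanged.
\begin{enumerate}
\item[(a)] $p^P_U$ commutes with $P\vee Q$, and $R_gp^P_UR_g^*=p^P_{g^{-1}U}$ for $g\in\Lambda$.
\item[(b)] $p^P_U$ lies in the von Neumann algebra generated by $Q$ and $\{R_g:g\in\Lambda_U\}$.
\item[(c)] $p^P_{U\cup U'}=p^P_U\wedge p^P_{U'}$. In particular, $p^P_U$ decreases as $U$ increases.
\item[(d)] $p^P_U$ commutes with $p^P_{U'}$ and with $p^Q_{U'}$.
\item[(e)] If $U\cap U'\neq\emptyset$, then $p^P_Up^Q_{U'}=0$.
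\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate from the definition, and (b) follows from \eqref{eq-dual}.

For (c), note that the intersection of a left coset of $\Lambda_{U^c}$ with a left coset of $\Lambda_{U'^c}$ is either empty or a left coset of $\Lambda_{(U\cup U')^c}$. Now apply Lemma \ref{lem-tight}(c).

By (c), it suffices to prove (d) when $U$ and $U'$ are equal or disjoint. In both cases $\Lambda_U$ preserves $U'$, so the claim follows from (a) and (b).

For (e), we may assume by (c) that $U=U'\neq\emptyset$. A \twoone factor has no nonzero modules which are finite-dimensional over $\bC$, so Lemma \ref{lem-dual} gives
\begin{equation}
\label{eq-nojoint}
\cI(P\vee Q,N_{U^c})\subset\cJ(\bC q,N_U)=0.
\end{equation}
Let $\xi$ lie in the ranges of both $p^P_U$ and $p^Q_U$, and let $\ee>0$. By Lemma \ref{lem-tight} there are $\eta_1,\ldots,\eta_k$ such that $\cU(Q)\xi$ lies within $\ee$ of $\sum_j\eta_j(N_{U^c})_1$. The projection $p^P_U$ commutes with $Q$ and with the right action of $N_{U^c}$, so we may replace $\eta_j$ by $p_U^P\eta_j$. Applying Lemma \ref{lem-tight} to $P$ and to each $\eta_j$, we see that $\xi$ satisfies condition (b) of that lemma for the group $\cG$. By \eqref{eq-nojoint}, $\xi=0$.
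\end{proof}

\begin{lem}
\label{lem-escape}
For every finite set $J\subset I$ and every $\delta>0$ there is $a=\sum_ga_gu_g\in\cG$ with $\sum_{g:\,gJ\cap J\neq\emptyset}|a_g|^2<\delta$.
\end{lem}

\begin{proof}
For $f\in J$, let $e_f$ be the projection onto $\ell^2(\{g:gf\in J\})$. It has finite trace in the basic construction for $N_{U_f^c}\subset N$. If the lemma fails, then $\sum_{f\in J}\inp{a^*e_fa\,q}{q}\geq\delta$ for all $a\in\cG$. Average the tuples $(a^*e_fa)_{f\in J}$ as in the proof of Lemma \ref{lem-tight}. This gives a nonzero tuple of positive elements of finite trace which commute with $P\vee Q$, contrary to \eqref{eq-nojoint}.
\end{proof}

By Lemma \ref{lem-support}, the operators
$$b_U=1-p^P_U-p^Q_U,\qquad U\neq\emptyset,$$
are commuting projections on $\cH$ which increase with $U$. The projection $b_U$ is the event that neither $P$ nor $Q$ acts trivially on $U$. Our next goal is to avoid this event for all cylinders of some length at once.

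\section{Deforming Inside a Generalized Wreath Product}
\label{sect-deform}

Consider the generalized Bernoulli crossed product
$$\tilde N=L^\infty(\{\pm1\}^I)\rtimes\Lambda=L\big((\bZ/2\bZ)^{(I)}\rtimes\Lambda\big).$$
Let $s_f$, $f\in I$, be the coordinate functions, so that $u_gs_fu_g^*=s_{gf}$. For a finite set $S\subset I$ put $s_S=\prod_{f\in S}s_f$ and $U_S=\bigcup_{f\in S}U_f$. The $s_S$ form an orthonormal basis of $\cF=L^2(\{\pm1\}^I)$. We identify $L^2(\tilde N)$ with $L^2(N)\otimes\cF$ by $xs_S\mapsto x\otimes s_S$. Let $n_f$ be the projection of $\cF$ onto the closed span of $\{s_S:f\in S\}$.

\begin{lem}
\label{lem-weak}
The $N$-$N$-bimodule $L^2(\tilde N)$ is weakly contained in $L^2(N)$.
\end{lem}

\begin{proof}
The setwise stabilizer of $S$ contains $\Lambda_{U_S^c}$ with index at most $|S|!$. So $L^2(\tilde N)$ embeds in a direct sum of bimodules $L^2(N)\otimes_{N_{U^c}}L^2(N)$. Each of these is weakly contained in $L^2(N)$ by the weak bicentralization argument of \cite{BMO20}. Namely, its cyclic vector has coefficient $(x,y)\mapsto\tau(E_{N_{U^c}}(x)y)$. By Lemma \ref{lem-commutant}, this is a pointwise limit of convex combinations of the coefficients $\tau(u_h^*xu_hy)$, $h\in\Lambda_U$, of $L^2(N)$.
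\end{proof}

For $g\in\Lambda$, the function $\beta_g=1_{g^{-1}I_0}-1_{I_0}$ on $I$ has finite support, and $\beta_{gh}(f)=\beta_g(hf)+\beta_h(f)$. Hence for $\theta\in\bR$ the formulas
$$\alpha_\theta(u_g)=u_g\eta_g,\qquad\eta_g=\prod_{f\in I}\big(\cos(\theta\beta_g(f))+i\sin(\theta\beta_g(f))s_f\big)$$
define a trace-preserving embedding $\alpha_\theta:N\to\tilde N$. For every $x\in N$ we have $\|\alpha_\theta(x)-x\|_2\to0$ as $\theta\to0$. The next lemma is Popa's spectral gap argument \cite{Po08}.

\begin{lem}
\label{lem-close}
There is $\theta\in(0,1)$ with the following property. For every $a\in\cG$ there are $\tilde x\in Q'\cap q\tilde Nq$ and $\tilde y\in P'\cap q\tilde Nq$ such that $\|\alpha_\theta(a)-\tilde x\tilde y\|_2\leq\frac12\|q\|_2$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem-transfer} and \ref{lem-weak}, there are $a_1,\ldots,a_k\in P$ which witness the spectral gap of $P$ in $q\tilde Nq$. For $y\in\cU(Q)$ we have
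\begin{align*}
\|[a_i,q\alpha_\theta(y)q]\|_2&\leq2\|\alpha_\theta(a_i)-a_i\|_2,\\
\|q\alpha_\theta(y)q-\alpha_\theta(y)\|_2&\leq2\|\alpha_\theta(q)-q\|_2.
\end{align*}
So for small $\theta$, independent of $y$, the contraction $\tilde y=E_{P'\cap q\tilde Nq}(q\alpha_\theta(y)q)$ lies within $\frac14\|q\|_2$ of $\alpha_\theta(y)$. Argue in the same way for $x\in\cU(P)$, and multiply.
\end{proof}

We now show that, on the event $b_{U_f}$, the product $\tilde x\tilde y$ does not involve the coordinate $s_f$.

\begin{lem}
\label{lem-nobad}
Let $f\in I$. The projection $b_{U_f}\otimes n_f$ on $\cH\otimes\cF$ commutes with left multiplication by $P'\cap q\tilde Nq$ and by $Q'\cap q\tilde Nq$. In particular, it annihilates the vectors $\tilde x\tilde y$ of Lemma \ref{lem-close}.
\end{lem}

\begin{proof}
By symmetry it is enough to treat $\tilde y\in P'\cap q\tilde Nq$. Define bounded operators $c_S$ on $\cH$ by
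$$\tilde y(\xi\otimes s_{S'})=\sum_Sc_S\xi\otimes s_{S\triangle S'}.$$
Left multiplication by $\tilde y$ commutes with $P$ and with the right action of $\Lambda$. Thus each $c_S$ commutes with $P$, and $c_SR_g=R_gc_{gS}$. In particular, $c_S$ is right $N_{U_S^c}$-modular, and
$$\Tr(c_S^*c_S)=\sum_{g\in\Lambda/\Lambda_{U_S^c}}\|c_S(qu_g)\|_2^2=\sum_{g\in\Lambda/\Lambda_{U_S^c}}\|c_{gS}(q)\|_2^2\leq|S|!\,\|\tilde y\|_2^2<\infty.$$
So the left and right supports of $c_S$ are suprema of finite-trace projections which commute with $P$. This means that
\begin{equation}
\label{eq-cS}
c_S=p^P_{U_S}\,c_S\,p^P_{U_S}.
\end{equation}

Let $U\subset X$ be clopen.

\underline{\textbf{Claim A:}} $\tilde y$ commutes with $p^P_U\otimes1$.

Let $\tilde\Sigma=(\bZ/2\bZ)^{(I)}\rtimes\Lambda_{U^c}$. For $F\subset\Lambda$ we have $e_{F\tilde\Sigma}=e_{F\Lambda_{U^c}}\otimes1$. By Lemma \ref{lem-tight}(c), the space $\cI(P,L\tilde\Sigma)\subset qL^2(\tilde N)$ therefore equals $p^P_U\cH\otimes\cF$. This space is invariant under $P'\cap q\tilde Nq$, which proves Claim A.

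\underline{\textbf{Claim B:}} $\tilde y$ commutes with $p^Q_U\otimes1$.

We check that every $c_S$ commutes with $p^Q_U$. If $U\cap U_S=\emptyset$, then $c_S$ commutes with $P$ and with $R_g$ for all $g\in\Lambda_U$, and Lemma \ref{lem-support}(b) applies. If $U\cap U_S\neq\emptyset$, then $c_Sp^Q_U=p^Q_Uc_S=0$ by \eqref{eq-cS} and Lemma \ref{lem-support}(e). This proves Claim B.

By the two claims, $\tilde y$ commutes with $b_{U_f}\otimes1$. If $f\in S$, then $b_{U_f}c_S=0$ by \eqref{eq-cS}. So the operator $(b_{U_f}\otimes1)\tilde y$ involves only sets $S$ with $f\notin S$, and it commutes with $1\otimes n_f$. Hence $\tilde y$ commutes with $b_{U_f}\otimes n_f$. For the last assertion, note that $\tilde x\tilde y=\tilde x\tilde y(q\otimes1)$ and $n_f1=0$.
\end{proof}

\begin{prop}
\label{prop-cover}
There is $k\geq k_0$ such that
$$\prod_{|\mu|=k,\ C_\mu\subset X}\big(p^P_{C_\mu}+p^Q_{C_\mu}\big)\neq0.$$
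\end{prop}

\begin{proof}
Fix $\theta$ as in Lemma \ref{lem-close}, and choose $k\geq k_0$ such that $\gamma:=(\cos\theta)^{k-k_0}<1/2$. In this proof $\mu$ ranges over the finite set $\Omega$ of paths of length $k$ with $C_\mu\subset X$.

Suppose that the product is zero. Then the commuting projections $b_{C_\mu}$ have supremum $1_\cH$. So we can choose mutually orthogonal projections $d_\mu\leq b_{C_\mu}$ with sum $1_\cH$. We regard them as projections on $L^2(N)$. Define projections on $\cF$ by
$$\Phi_\mu=\prod_{f\geq\iota_\mu,\ f\in I_0}(1-n_f),\qquad\Psi_\mu=\prod_{f\geq\iota_\mu,\ f\notin I_0}(1-n_f),$$
and let $\Pi=\sum_\mu d_\mu\otimes\Phi_\mu\Psi_\mu$. If $f\geq\iota_\mu$, then $d_\mu\leq b_{U_f}$. So Lemma \ref{lem-nobad} shows that the projection $\Pi$ fixes each vector $\tilde x\tilde y$. By Lemma \ref{lem-close},
\begin{equation}
\label{eq-lower}
\|\Pi\alpha_\theta(a)\|_2\geq\tfrac12\|q\|_2\qquad\text{for all }a\in\cG.
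\end{equation}

We will contradict this. For $a=\sum_ga_gu_g\in\cG$, write
$$\xi=\alpha_\theta(a)=\sum_ga_gu_g\otimes\eta_g,\qquad\xi_\mu=\sum_{g:\ g\iota_\mu\notin I_0}a_gu_g\otimes\eta_g.$$

\underline{\textbf{Claim A:}} $(1\otimes\Psi_\mu)\xi_\mu=\xi_\mu$ and $\|(d_\mu\otimes\Phi_\mu)\xi_\mu\|_2\leq\gamma\|(d_\mu\otimes1)\xi_\mu\|_2$.

Suppose that $g\iota_\mu\notin I_0$ and $f\geq\iota_\mu$. Then $gf\notin I_0$. So $\beta_g(f)=0$ if $f\notin I_0$, which gives the first assertion, and $\beta_g(f)=-1$ if $f\in I_0$. Thus all the vectors $\eta_g$ which occur in $\xi_\mu$ have the same tensor factor
$$\prod_{f\geq\iota_\mu,\ f\in I_0}(\cos\theta-i\sin\theta\,s_f)$$
in the coordinates on which $\Phi_\mu$ acts. This factor splits off from $\xi_\mu$, and also from $(d_\mu\otimes1)\xi_\mu$. By \eqref{eq-ancestors}, $\Phi_\mu$ multiplies its norm by at most $\gamma$. This proves Claim A.

\underline{\textbf{Claim B:}} For every $\delta>0$ there is $a\in\cG$ such that $\|(1\otimes\Psi_\mu)\xi-\xi_\mu\|_2\leq\delta$ for all $\mu\in\Omega$.

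By Claim A, the square of this norm is $\sum_{g:\,g\iota_\mu\in I_0}|a_g|^2\|\Psi_\mu\eta_g\|_2^2$. Suppose that $g\iota_\mu=\iota_\nu$. By \eqref{eq-ancestors}, at least $|\nu|-k_0+1$ elements $f\in g^{-1}I_0$ satisfy $f\geq\iota_\mu$, and at most $k+1$ of them lie in $I_0$. The others have $\beta_g(f)=1$, so
$$\|\Psi_\mu\eta_g\|_2\leq(\cos\theta)^{|\nu|-k_0-k}.$$
Choose $l\geq k$ so that the terms with $|\nu|>l$ contribute at most $\delta^2/2$, for every $a$. Lemma \ref{lem-escape}, applied to $J=\{\iota_\nu\in I_0:|\nu|\leq l\}$, gives $a$ for which the remaining terms also contribute at most $\delta^2/2$. This proves Claim B.

For $a$ as in Claim B, the two claims give
\begin{align*}
\|(d_\mu\otimes\Phi_\mu\Psi_\mu)\xi\|_2&\leq\gamma\|(d_\mu\otimes1)\xi_\mu\|_2+\delta\\
&\leq\gamma\|(d_\mu\otimes\Psi_\mu)\xi\|_2+2\delta\ \leq\ \gamma\|(d_\mu\otimes1)\xi\|_2+2\delta.
\end{align*}
The $d_\mu$ are orthogonal and $\|\xi\|_2=\|q\|_2$. Hence $\|\Pi\xi\|_2\leq\gamma\|q\|_2+2\delta|\Omega|^{1/2}$. For small $\delta$ this contradicts \eqref{eq-lower}.
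\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For a clopen set $U\subset X$ put
$$z_U=p^P_{U^c}\,p^Q_U.$$
By Lemma \ref{lem-support}, these projections are mutually orthogonal, commute with $P\vee Q$, and satisfy $R_gz_UR_g^*=z_{g^{-1}U}$. Expanding the product in Proposition \ref{prop-cover} and using Lemma \ref{lem-support}(c), we find $U$ with $z_U\neq0$. Since $P$ and $Q$ are diffuse, $p^P_X=p^Q_X=0$. So $U\neq\emptyset$ and $U\neq X$.

The nonzero projection $\sum_{U'\in\Lambda U}z_{U'}$ commutes with the right action of $N$ and with $P\vee Q$. It is therefore left multiplication by a projection in $(P\vee Q)'\cap qNq=\bC q$. Thus
\begin{equation}
\label{eq-orbit}
\sum_{U'\in\Lambda U}z_{U'}=1_\cH,\qquad\text{and}\qquad z_{U'}=0\ \text{ if }U'\notin\Lambda U.
\end{equation}

Let $N_0=L(\Norm(U))$, which is a factor by Lemma \ref{lem-commutant}. The space $z_U\cH$ is a right $N_0$-module of dimension
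$$\sum_{g\in\Lambda/\Norm(U)}\|z_U(qu_g)\|_2^2=\sum_{g\in\Lambda/\Norm(U)}\|z_{gU}(q)\|_2^2=\tau(q).$$
Pick a projection $r\in N_U$ with $\tau(r)=\tau(q)$ and a right $N_0$-modular unitary $rL^2(N_0)\to z_U\cH$. Let $v\in\cH$ be the image of $r$. For $g\in\Norm(U)$ we have $\inp{vu_g}{v}=\tau(ru_g)$. For $g\notin\Norm(U)$ both sides vanish, because $vu_g\in z_{g^{-1}U}\cH$. Hence $v^*v=r$, so $v$ is a partial isometry in $N$. Comparing traces gives $vv^*=q$. The space $z_U\cH=vL^2(N_0)$ is invariant under $P\vee Q$, and so $v^*(P\vee Q)v\subset rN_0r$. This proves (a).

Now let $\Lambda=\cV(E,X)$. Then $\Norm(U)=\Lambda_U\times\Lambda_{U^c}$, and $rN_0r=rN_Ur\ovt N_{U^c}$. The bimodule $z_U\cH$ is contained in $\cI(P,N_U)$ and in $\cI(Q,N_{U^c})$. Therefore $v^*Pv\prec rN_Ur$ and $v^*Qv\prec N_{U^c}r$ inside $rN_0r$. Part (b) follows from Lemma \ref{lem-OP}.
\end{proof}

\section{Applications}
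\label{sect-applications}

We first restate Theorem \ref{thm-main}(b) in terms of bimodules and add a uniqueness statement.

\begin{prop}
\label{prop-match}
Let $M=L(\cV(E,X))$ and $N=L(\cV(E',X'))$, and let $\cH$ be an $M$-$N$ equivalence of dimension $t$. Let $\emptyset\neq W\subsetneq X$ be clopen. Then there are a clopen set $\emptyset\neq U\subsetneq X'$ and a number $s>0$ with the following properties.
\begin{enumerate}
\item[(a)] $\cH$ contains an $M_W$-$N_U$ equivalence of dimension $s$ and an $M_{W^c}$-$N_{U^c}$ equivalence of dimension $t/s$.
\item[(b)] If $\cH$ contains an $M_W$-$N_{U'}$ equivalence of dimension $s_1$, for some nonempty clopen set $U'\subset X'$, then $[U']=[U]$ and $s_1=s$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop-local}, $(P,Q)=(M_W,M_{W^c})$ is a spectral gap pair in $M$, and this is all we use about it. Let $p\in P$ be a projection of trace $1/d$, where $d\geq t$. Passing to $p\cH$ and to the pair $(pPp,Qp)$ of Example \ref{eg-corner} divides $t$, $s$ and $s_1$ by $d$, and does not otherwise affect the statement. So we may assume that $\cH=qL^2(N)$, where $\tau(q)=t$, and that $(P,Q)$ is a spectral gap pair in $qNq$.

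Take $U$ and $z_U$ as in the proof of Theorem \ref{thm-main}. Part (b) of that theorem says that $z_U\cH\cong\cL\otimes\cL'$, where $\cL$ is a $P$-$N_U$ equivalence of some dimension $s$ and $\cL'$ is a $Q$-$N_{U^c}$ equivalence of dimension $t/s$. This gives (a).

Let $\cL_1\subset\cH$ be a $P$-$N_{U'}$ equivalence. It has finite dimension on both sides, so \eqref{eq-dual} gives
$$\cL_1\subset\cI(P,N_{U'})\cap\cJ(P,N_{U'})=z_{U'}\cH.$$
By \eqref{eq-orbit}, $U'=gU$ for some $g\in\cV(E',X')$. Thus $[U']=[U]$. Moreover, $\cL_1u_g$ is an irreducible $P$-$N_U$-subbimodule of $z_U\cH$, which is a multiple of $\cL$. Hence $\cL_1u_g\cong\cL$ and $s_1=s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-SFT}]
Let $\cH$ be an $M$-$N$ equivalence of dimension $t$, with $M$ and $N$ as above. For a clopen set $\emptyset\neq W\subsetneq X$, Proposition \ref{prop-match} gives a well-defined class $[U]\in K_{E'}$ and a well-defined number $s>0$. Left multiplication by $u_g$ shows that these do not change when $W$ is replaced by $gW$, for $g\in\cV(E,X)$. So they depend only on $[W]$, and we obtain maps
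$$\kappa:K_E\to K_{E'},\qquad s:K_E\to(0,\infty).$$
By Proposition \ref{prop-match}(a),
\begin{equation}
\label{eq-complement}
\kappa([W])+\kappa([W^c])=[X'],\qquad s([W])\,s([W^c])=t.
\end{equation}

We claim that $\kappa$ and $s$ are homomorphisms. Any two elements of $K_E$ are the classes of disjoint nonempty clopen sets $W_1,W_2$ with $W=W_1\cup W_2\subsetneq X$. Let $\cL\subset\cH$ be an $M_W$-$N_U$ equivalence, so that $[U]=\kappa([W])$ and $\cL$ has dimension $s([W])$. Since $M_W=L(\cV(E,W))$ and $N_U=L(\cV(E',U))$, we may apply Proposition \ref{prop-match}(a) to $\cL$ and $W_1$. We get a partition $U=U_1\sqcup U_2$ and, for $j=1,2$, an $M_{W_j}$-$N_{U_j}$ equivalence of dimension $s_j$ inside $\cL$, with $s_1s_2=s([W])$. These equivalences lie in $\cH$. So Proposition \ref{prop-match}(b) gives $[U_j]=\kappa([W_j])$ and $s_j=s([W_j])$, and the claim follows.

Now \eqref{eq-complement} reads $\kappa([X])=[X']$ and $s([X])=t$. In particular, $t=1$ if $[X]$ has finite order. Finally, the contragredient bimodule $\overline\cH$ gives a homomorphism $K_{E'}\to K_E$ in the same way. If $\cL\subset\cH$ is an $M_W$-$N_U$ equivalence, then $\overline\cL\subset\overline\cH$ is an $N_U$-$M_W$ equivalence, and conversely. Hence this homomorphism is the inverse of $\kappa$.
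\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-HT}]
Assume (a). By Theorem \ref{thm-SFT}, $t=1$ and there is an isomorphism $\bZ/(n-1)\bZ\to\bZ/(n'-1)\bZ$ which sends $r$ to $r'$. So $n=n'$, and $r$ and $r'$ have the same order modulo $n-1$. This is (b). Pardo's theorem \cite{Pa11} says that (b) implies (c), and clearly (c) implies (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-prime}]
Let $N=L\Lambda$. If $\Lambda=\Lambda_U\times\Lambda_{U^c}$, then $N$ is not prime, by Lemma \ref{lem-commutant}. Conversely, suppose $N=P\ovt Q$ for \twoone factors $P$ and $Q$. By Example \ref{eg-tensor} this is a spectral gap pair, so the proof of Theorem \ref{thm-main} gives a clopen set $\emptyset\neq U\subsetneq X$ with $z_U\neq0$. By \eqref{eq-dual}, $N_U\prec_NP$ and $N_{U^c}\prec_NQ$. Lemmas \ref{lem-commutant} and \ref{lem-OP} now show that $N_U$ and $N_{U^c}$ generate $N$. Thus $\Lambda=\Lambda_U\times\Lambda_{U^c}$.
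\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-T}]
The group $T$ is a micro-supported subgroup of $V$. Suppose that $N=LT$ is stably isomorphic to some $L(\cV(E,X))$. By Proposition \ref{prop-local} and Example \ref{eg-corner}, some corner $qNq$ contains a spectral gap pair $(P,Q)$. Since $E_P\circ E_Q$ is the trace of $qNq$, the two spectral gap inequalities show that every subfactor of $qNq$ which contains $P\vee Q$ is full. By Theorem \ref{thm-main}(a), a corner of the factor $L(\Norm(U))$ is full for some clopen set $\emptyset\neq U\subsetneq\{0,1\}^\bN$. So $L(\Norm(U))$ is full.

On the circle, $U$ and its complement each consist of $j\geq1$ dyadic arcs. The group $\Norm(U)$ permutes these $2j$ arcs, and the kernel of this action is a direct product of $2j$ copies of Thompson's group $F$. By Jolissaint \cite{Jo98}, $LF$ is McDuff. Hence $L(\Norm(U))$ has a finite index subfactor which is not full. This is impossible, because fullness passes to finite index subfactors (Proposition 1.11 of \cite{PP86}).
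\end{proof}

\begin{thebibliography}{99}

\bibitem{BMO20} J. Bannon, A. Marrakchi and N. Ozawa, \emph{Full factors and co-amenable inclusions}, Comm. Math. Phys. 378 (2020).

\bibitem{BZ22} E. Bashwinger and M. C. B. Zaremsky, \emph{Non-inner amenability of the Higman--Thompson groups}, preprint (2022).

\bibitem{Co76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem{Cu80} J. Cuntz, \emph{Automorphisms of certain simple $C^*$-algebras}, in Quantum Fields, Algebras, Processes, Springer (1980).

\bibitem{dSDK23} R. de Santiago, P. DeBonis and K. Khan, \emph{McDuff and prime von Neumann algebras arising from Thompson-like groups}, preprint (2023).

\bibitem{Fa03} D. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003).

\bibitem{HO17} U. Haagerup and K. K. Olesen, \emph{Non-inner amenability of the Thompson groups $T$ and $V$}, J. Funct. Anal. 272 (2017).

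\bibitem{Hi74} G. Higman, \emph{Finitely presented infinite simple groups}, Notes on Pure Mathematics 8, Australian National University (1974).

\bibitem{Hu09} B. Hughes, \emph{Local similarities and the Haagerup property}, Groups Geom. Dyn. 3 (2009).

\bibitem{IM22} Y. Isono and A. Marrakchi, \emph{Tensor product decompositions and rigidity of full factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{Jo98} P. Jolissaint, \emph{Central sequences in the factor associated with Thompson's group $F$}, Ann. Inst. Fourier 48 (1998).

\bibitem{Ma15} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. 705 (2015).

\bibitem{OP04} N. Ozawa and S. Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. 156 (2004).

\bibitem{Pa11} E. Pardo, \emph{The isomorphism problem for Higman--Thompson groups}, J. Algebra 344 (2011).

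\bibitem{Pa23} G. Patchell, \emph{Primeness of generalized wreath product II$_1$ factors}, arXiv:2305.07841.

\bibitem{PP86} M. Pimsner and S. Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem{Po06} S. Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).

\bibitem{Po08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Ru89} M. Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989).

\bibitem{Si11} T. Sinclair, \emph{Strong solidity of group factors from lattices in $SO(n,1)$ and $SU(n,1)$}, J. Funct. Anal. 260 (2011).

\bibitem{Va08} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of II$_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

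\end{thebibliography}

\end{document}
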